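# Tight Bounds for the Online Min-Sum Set Cover Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The online Min-Sum Set Cover (MSSC) problem extends list update to requests that are sets. An algorithm keeps a list of $n$ elements and receives sets of cardinality at most $r$. It pays the position of the first requested element, and it pays one for each swap of adjacent elements. Against the optimal dynamic solution, the best known competitive ratio was $O(r^2)$, due to Basiak, Bienkowski and Tatarczuk in the deterministic case.

We determine the optimal ratio up to constant factors, for all $n$ and $r$. For randomized algorithms it is $\Theta(\min\{r,\log n\}^2)$, and for deterministic ones it is $\Theta(\min\{r^2,n\})$. Our randomized algorithm is the first whose ratio is polylogarithmic in $n$ for arbitrary requests. Our lower bounds need no complexity assumptions. They show that on long lists the ratio $O(r^2)$ cannot be improved, even with randomization.

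## 1 Introduction

In the online MSSC problem [3], an algorithm maintains a ranking of items for a stream of users. Each user is described by the set of items they would accept, and scans the ranking until one of them appears. The algorithm pays for this scan and for every change to the ranking. If all sets are singletons, this is the list update problem [7], which has constant-competitive solutions. We ask how much is lost when the algorithm must also guess which element of a set is worth promoting.

### 1.1 Model and notation

Let $\mathcal U$ be a universe of $n\ge2$ elements. A permutation $\pi$ assigns to each $z\in\mathcal U$ its list position $\pi(z)\in\{1,\dots,n\}$. An input $\mathcal I$ consists of a permutation $\pi_0$ and a sequence of nonempty sets $R_1,R_2,\ldots\subseteq\mathcal U$, each of cardinality at most $r\le n$.

In step $t$, an algorithm pays the *access cost* $\min_{z\in R_t}\pi_{t-1}(z)$. It then picks $\pi_t$, without knowing later requests. Its *reordering cost* is the minimum number of adjacent swaps that turn $\pi_{t-1}$ into $\pi_t$. This equals the number of pairs that the two permutations order differently.

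We write $\log$ for the binary logarithm and $a^+$ for $\max\{a,0\}$.

### 1.2 Benchmarks

We work in the *dynamic scenario*, where the benchmark is the optimal offline solution Opt, which may reorder its list. An algorithm Alg is $c$-competitive if $\mathbf E[\mathrm{Alg}(\mathcal I)]\le c\cdot\mathrm{Opt}(\mathcal I)+\xi$ for all inputs $\mathcal I$. The constant $\xi$ may depend on $n$ and $r$. The input is fixed in advance, i.e., the adversary is oblivious.

In the easier *static scenario*, the benchmark is the best fixed permutation. The *learning scenario* additionally makes reordering free.

### 1.3 Previous results

Table 1 lists the bounds for the dynamic scenario.

| | randomized LB | randomized UB | deterministic LB | deterministic UB |
|---|---|---|---|---|
| previous | $\Omega(1)$ | $O(r^2)$ [2] | $\Omega(r)$ [3] | $O(r^2)$ [1] |
| **this paper** | $\boldsymbol{\Omega(\min\{r,\log n\}^2)}$ (Theorem 9) | $\boldsymbol{O(\min\{r,\log n\}^2)}$ (Theorem 7) | $\boldsymbol{\Omega(\min\{r^2,n\})}$ (Theorem 8) | |

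*Table 1: Lower and upper bounds stated for online MSSC in the dynamic scenario. Never reordering the list is trivially $n$-competitive.*

**Lower bounds.** Fotakis et al. [3] proved a deterministic lower bound of $\Omega(r)$, valid already in the static scenario. Basiak et al. [1] proved a bound of $\Omega(r^2)$ for a family of variants of their own algorithm, and left the general gap open.

For online set cover, Doron-Arad and Naor [8] and Levin [9] recently gave strong unconditional lower bounds for randomized algorithms. Levin's inner instance forces ratio $\Omega(q)$ using $2^{O(q)}$ requests, each of which can be covered in $O(q)$ ways. Embedded in a list, such an instance points to a bound linear in $\min\{r,\log n\}$, but not to a quadratic one.

**Upper bounds.** In the static and learning scenarios, the optimal deterministic ratio is $\Theta(r)$ [1, 3, 5]. For the dynamic scenario, Fotakis et al. [3] obtained $O(r^{3/2}\sqrt n)$. Bienkowski and Mucha [2] then gave a randomized $O(r^2)$-competitive algorithm, and Basiak et al. [1] reached the same ratio deterministically. For $r\ge\sqrt n$, none of these beats the trivial ratio $n$.

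**Offline approximations.** The best fixed permutation can be approximated within a factor of 4 [6]. For the dynamic optimum, Fotakis et al. [4] gave $O(\log^2n)$- and $O(r^2)$-approximations. Both round a linear program that depends on the whole input.

### 1.4 Our contribution

In Section 2, we present the randomized algorithm Raise-Decay-Round (RDR). In Sections 3 and 4, we show that it is $O(\min\{r,\log n\}^2)$-competitive, so it matches both offline guarantees of [4] online.

RDR uses geometric levels as in [2], multiplicative updates with a logarithmic potential as in fractional paging [10], and the rounding scheme of [4]. The new ingredient is a fractional solution that loses only a *constant* factor. We obtain it by keeping the values of each element on consecutive levels within a factor of 4.

In Section 5, we show that every deterministic algorithm has ratio $\Omega(\min\{r^2,n\})$. Hence the algorithm of [1] is optimal for $n\ge r^2$.

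In Section 6, we show that RDR is optimal among all randomized algorithms. This is our main technical contribution.

- As in [8, 9], the adversary gradually reveals information about a hidden cover, and an online algorithm needs $q$ times more elements than this cover has. In a list, it then also has to fetch them from $q$ times deeper positions.
- To gain both factors, one cover must stay hidden for $q^2$ rounds, rather than the $O(q)$ rounds of [8, 9]. We achieve this by local decoding of low-degree polynomials (see [13]).
- To keep requests of size $O(q)$ and lists of length $2^{O(q)}$, we add two tools from hardness of approximation: the long code, as in [11], and random partitions of labels, as in [12]. One step guesses a subtree from a family of exponential size, a device that also appears in [9].

## 2 Our algorithm RDR

Let $H=\lceil\log n\rceil$. For each element $z$ and each *level* $j\in\{0,\dots,H\}$, RDR stores a number $x_j(z)\in(0,1]$. Informally, it is the fraction of $z$ kept within the first $O(2^j)$ positions. We write $x_j(A)=\sum_{z\in A}x_j(z)$. The state $x$ evolves deterministically and satisfies two invariants.

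- **(I1)** For all $z$, $x_H(z)=1$, and $x_{j+1}(z)/4\le x_j(z)\le x_{j+1}(z)$ for $j<H$.
- **(I2)** For all $j$, $x_j(\mathcal U)\le32\cdot2^j$.

Initially, $x_j(z)=\min\{1,4^{\,j-\lceil\log\pi_0(z)\rceil}\}$. This satisfies (I1). It satisfies (I2) because $x_j(\mathcal U)\le2^j+\sum_{i>j}2^{i-1}4^{j-i}\le\frac32\cdot2^j$.

Let $\sigma=2\min\{r,\ln n\}$, so $\sigma>1$. At the beginning, RDR draws independent thresholds $\theta_z$, uniform in $(0,1]$. A state $x$ defines the nested sets
$$Y_j=\{z:\sigma\, x_j(z)\ge\theta_z\},$$
with $Y_H=\mathcal U$. The *level of $z$* is the smallest $j$ with $z\in Y_j$. The *list of $x$* orders the elements by level and breaks ties by $\pi_0$.

**Algorithm 1: A single step of RDR on request $R$.** Let $s$ be the largest level with $x_s(R)<1/2$. If there is none, set $s=-1$ and $x'=x$, and go to Line 3.

1. **Raise.** For each $z\in R$, find the number $v_z$ such that
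$$\sum_{j\ge s}2^j\,(v_z-x_j(z))^+=2^s x_s(z),\tag{1}$$
and set $y_j(z)=\max\{x_j(z),\ \min\{1,4^{j-s}\}\cdot v_z\}$ for all $j$. For $z\notin R$, set $y_j(z)=x_j(z)$.
2. **Decay.** Let $\delta_j=y_j(\mathcal U)-x_j(\mathcal U)$ and $\eta_j=(\delta_j+\dots+\delta_H)/(16\cdot2^j)$. For all $z$, set $x'_H(z)=1$, and for $j=H-1,\dots,0$ set
$$x'_j(z)=\frac{y_j(z)+\eta_j\,x'_{j+1}(z)/4}{1+\eta_j}.$$
3. **Round.** Make $x'$ the current state and switch to the list of $x'$.

A step takes $O(n\log n)$ arithmetic operations.

## 3 Basic properties and analysis framework

We first check that the algorithm is well defined and preserves its invariants. In the next two lemmas, $x$ satisfies (I1) and (I2), and $s\ge0$.

**Lemma 1.** *For each $z\in R$, equation (1) has a unique solution, and $x_s(z)<v_z\le2x_s(z)$. The state $y$ satisfies (I1). Moreover, $\sum_j2^j\delta_j\le2^s$ and $\sum_j4^j\eta_j\le2^s/8$.*

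*Proof.* The left side of (1) is continuous in $v_z$. It vanishes up to $x_s(z)$ and is strictly increasing afterwards. At $2x_s(z)$ it is at least $2^sx_s(z)$. This proves the first claim, and also shows that $v_z<1$ and $y_H(z)=1$.

Both sequences in the maximum defining $y_j(z)$ satisfy the inequalities of (I1). Hence so does their maximum.

By (1), $\sum_{j\ge s}2^j\delta_j=2^sx_s(R)$. For $j<s$, (I1) gives $x_j(z)\ge4^{j-s}x_s(z)$, and so
$$y_j(z)-x_j(z)\le4^{j-s}(v_z-x_s(z))\le4^{j-s}x_s(z).$$
Thus $\sum_j2^j\delta_j\le\frac87\cdot2^sx_s(R)\le2^s$. Finally,
$$\sum_j4^j\eta_j=\frac1{16}\sum_i\delta_i\sum_{j\le i}2^j\le\frac18\sum_i2^i\delta_i\le\frac{2^s}8.\qquad\square$$

**Lemma 2.** *The state $x'$ satisfies (I1) and (I2). For all $j$ and $z$, we have $y_j(z)/(1+\eta_j)\le x'_j(z)\le y_j(z)$. Moreover,*
$$\sum_j2^j\sum_z|x'_j(z)-x_j(z)|\le5\cdot2^s.$$

*Proof.* The bound $x'_j(z)\ge y_j(z)/(1+\eta_j)$ is immediate. We prove the other claims of the first two sentences by downward induction on $j$, omitting the argument $z$. The case $j=H$ is trivial.

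Let $j<H$. Then $x'_{j+1}/4\le y_{j+1}/4\le y_j$, and $x'_j$ is a convex combination of $x'_{j+1}/4$ and $y_j$. Hence $x'_{j+1}/4\le x'_j\le y_j$.

As $\eta_{j+1}\le\eta_j/2$, we have $y_j\le y_{j+1}\le(1+\eta_j/2)\,x'_{j+1}$. Therefore
$$x'_j\le\frac{1+3\eta_j/4}{1+\eta_j}\,x'_{j+1}\le x'_{j+1}.$$
As $\delta_j\le16\cdot2^j\eta_j$, we also have
$$x'_j(\mathcal U)\le\frac{32\cdot2^j+\delta_j+16\cdot2^j\eta_j}{1+\eta_j}\le32\cdot2^j.$$

For the last claim, $y_j-x'_j\le\eta_jx'_j$. By (I2) and Lemma 1, the sum in question is at most $\sum_j2^j\delta_j+32\sum_j4^j\eta_j\le5\cdot2^s$. $\square$

### 3.1 Amortized analysis

An offline algorithm is *MTF-based* if, after each request, it moves one requested element to the front and does nothing else. The following lemma is proved in [1], and is derived there from [7].

**Lemma 3.** *For every input $\mathcal I$, some MTF-based algorithm Off satisfies $\mathrm{Off}(\mathcal I)\le4\cdot\mathrm{Opt}(\mathcal I)$.*

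We fix this algorithm and denote its current permutation by $\pi^*$. We split each step into two stages. First, Off serves the request and moves an element $u\in R$ to the front. Second, RDR updates its state. We will show that $2^s$ is amortized against $O(1)$ times the cost of Off, and that the expected cost of RDR is $O(\sigma^2)\cdot2^s$.

### 3.2 Potential function

Let $h_j(z)=\ln(1/x_j(z))$ and $\ell(z)=\lceil\log\pi^*(z)\rceil$. We define
$$\Phi_z(\ell)=2^\ell h_\ell(z)+\sum_{j=\ell}^H2^jh_j(z),\qquad\Phi=\sum_{z\in\mathcal U}\Phi_z(\ell(z)).$$
The potential is non-negative. It is initially zero, because then $x_j(z)=1$ for all $j\ge\ell(z)$.

**Lemma 4.** *In the first stage of a step, $\Delta\Phi\le6\cdot\Delta\mathrm{Off}$.*

*Proof.* By (I1),
$$\Phi_z(\ell)-\Phi_z(\ell+1)=2^{\ell+1}\big(h_\ell(z)-h_{\ell+1}(z)\big)\in[0,\ 2^{\ell+1}\ln4].$$
Hence the elements that are pushed back do not increase $\Phi$. The potential of $u$ grows by at most $2^{\ell(u)+1}\ln4\le6\,\pi^*(u)$, where $\ell(u)$ and $\pi^*(u)$ are taken before the move. Off pays at least 1 for the access and $\pi^*(u)-1$ for the move. $\square$

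## 4 Analysis in the dynamic scenario

We start with the second stage, and then bound the cost of rounding.

**Lemma 5.** *If $s\ge0$, then $\Delta\Phi\le-2^s/4$ in the second stage.*

*Proof.* Raising does not increase any $h_j(z)$. At this point $\ell(u)=0$. For $j\ge s$, the value $x_j(u)$ is either unchanged or raised to $v_u$. Using $\ln(b/a)\ge(b-a)/b$, equation (1) and Lemma 1, the potential of $u$ drops by at least
$$\sum_{j\ge s}2^j\,\frac{(v_u-x_j(u))^+}{v_u}=\frac{2^sx_s(u)}{v_u}\ge\frac{2^s}2.$$

By Lemma 2, the decay increases each $h_j(z)$ by at most $\eta_j$. The term $h_j(z)$ occurs in $\Phi$ only for the at most $2^j$ elements with $\ell(z)\le j$, and its coefficient is at most $2\cdot2^j$. So the decay adds at most $2\sum_j4^j\eta_j\le2^s/4$. $\square$

**Lemma 6.** *If a step starts with the list of $x$, then the expected cost of RDR in this step is $O(\sigma^2)\cdot2^s$.*

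*Proof.* By (I2), $\mathbf E|Y_j|\le32\sigma\cdot2^j$. The same holds for the sets $Y'_j$ defined by $x'$.

*Access cost.* We have $s<H$ and $x_{s+1}(R)\ge1/2$. If $\sigma x_{s+1}(z)\ge1$ for some $z\in R$, then $R$ surely intersects $Y_{s+1}$. This is always the case when $\sigma=2r$. Otherwise $\sigma=2\ln n$, and $R$ avoids $Y_{s+1}$ with probability
$$\prod_{z\in R}(1-\sigma x_{s+1}(z))\le e^{-\sigma/2}=1/n.$$
Hence the expected access cost is at most $\mathbf E|Y_{s+1}|+1=O(\sigma)\cdot2^s$.

*Reordering cost.* Suppose that $z$ precedes $w$ in the old list and follows it in the new one. Ties are broken consistently, so at least one of them changes its level.

- If $z$ does, we charge the pair to $z$. The new level of $w$ is at most the new level of $z$.
- Otherwise, we charge the pair to $w$. The old level of $z$ is at most the old level of $w$.

In both cases, let $j+1$ be the larger of the two levels of the charged element. This element lies in $Y_j\triangle Y'_j$, and the other one lies in $Y_{j+1}\cup Y'_{j+1}$. So the cost is at most
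$$\sum_{j<H}\sum_z\mathbf 1[z\in Y_j\triangle Y'_j]\cdot\big|(Y_{j+1}\cup Y'_{j+1})\setminus\{z\}\big|.$$
The first factor depends only on $\theta_z$, and the second only on the other thresholds. Their expectations are at most $\sigma|x'_j(z)-x_j(z)|$ and $128\sigma\cdot2^j$, respectively. By Lemma 2, the expected cost is at most $640\sigma^2\cdot2^s$. $\square$

**Theorem 7.** *RDR is $O(\min\{r,\log n\}^2)$-competitive in the dynamic scenario.*

*Proof.* Let $s_t$ be the value of $s$ in step $t$. We sum Lemmas 4 and 5 over all steps, and note that Off pays at least 1 in each step with $s_t=-1$. This gives
$$\sum_t2^{s_t}\le25\cdot\mathrm{Off}(\mathcal I)\le100\cdot\mathrm{Opt}(\mathcal I).$$
Lemma 6 applies to all steps except the first, which costs at most $n^2$. Hence $\mathbf E[\mathrm{RDR}(\mathcal I)]\le O(\sigma^2)\cdot\mathrm{Opt}(\mathcal I)+n^2$. $\square$

## 5 Lower bound for deterministic algorithms

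As in [1, 3], the adversary requests elements from the tail of the algorithm's list. The offline solution is obtained by averaging over permutations, as in [3], but it also moves one element per phase.

**Theorem 8.** *For $n\ge16$, every deterministic algorithm has competitive ratio at least $k^2/40$, where $k=\min\{r,\lfloor\sqrt n\rfloor\}$. Consequently, the optimal deterministic ratio is $\Theta(\min\{r^2,n\})$.*

*Proof.* The input consists of phases. When a phase starts, the last $k$ elements on the list of Alg become *active*. Their positions exceed $3n/4$. An element stops being active once Alg places it at a position at most $n/2$. Each request is the set of active elements. The phase ends after $k$ requests, or as soon as fewer than $k/2$ elements are active.

If the phase has $k$ requests, Alg pays at least $kn/2$ for accesses. Otherwise, more than $k/2$ elements have advanced by more than $n/4$ positions each, and one swap advances only one element. In both cases, Alg pays at least $kn/8$.

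Off starts by switching to a uniformly random permutation, on which the input does not depend. The last request $R$ of a phase has at least $k/2$ elements and is contained in all requests of that phase. Before the phase, Off moves its first element of $R$ to the front, and after the phase it moves it back. The expected position of this element is $(n+1)/(|R|+1)\le2n/k$. So Off pays at most $4n/k+k\le5n/k$ per phase in expectation.

The initial cost of Off is at most $n^2$, so letting the number of phases grow proves the lower bound. The matching upper bound is attained by the $O(r^2)$-competitive algorithm of [1], or by never reordering. $\square$

## 6 Lower bound for randomized algorithms

**Theorem 9.** *Every randomized algorithm has competitive ratio $\Omega(\min\{r,\log n\}^2)$. Consequently, the optimal randomized ratio is $\Theta(\min\{r,\log n\}^2)$.*

The proof rests on the following gadget. It describes a hidden set $S$ of density $1/q$ that serves $q^2$ rounds of requests. In each round, any set of small constant density that is prepared in advance is likely to need $\Omega(|S|)$ additional elements.

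**Lemma 10.** *Let $\varepsilon=2^{-17}$. There is an integer $C$ such that for every sufficiently large power $q$ of 1024 there exist:*

- *a set $V$ with $|V|=qk\le2^q$, and a finite set of messages;*
- *a set $S(m_1,\dots,m_{q^2})\subseteq V$ of cardinality $k$, for every sequence of $q^2$ messages;*
- *a distribution $\mathcal D_t(m)$ over subsets of $V$ of cardinality at most $Cq$, for every $t\le q^2$ and every message $m$.*

*They have the following properties.*

**(a)** *Every set in the support of $\mathcal D_t(m_t)$ intersects $S(m_1,\dots,m_{q^2})$.*

**(b)** *Fix $t$ and $A\subseteq V$ with $|A|\le\varepsilon|V|$. For at least half of the messages $m$, every $N\subseteq V$ with $|N|\le\varepsilon k$ satisfies*
$$\Pr_{R\sim\mathcal D_t(m)}[R\cap(A\cup N)=\emptyset]\ge2^{-Cq}.$$

### 6.1 From the gadget to the lower bound

*Proof of Theorem 9.* Take the largest $q$ allowed in Lemma 10 with $Cq\le r$ and $(C+2)q\le\log n$. If there is none, then $\min\{r,\log n\}=O(1)$ and the claim is trivial. Otherwise $q=\Omega(\min\{r,\log n\})$.

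We use $T=q\cdot2^{Cq}$ disjoint copies of $V$, which have $qkT\le n$ elements in total. We may assume that $n=qkT$. Indeed, Off can keep the unused elements at its list end, and deleting them from the lists of Alg does not increase its cost.

*The input.* Each copy gets its own sequence of $q^2$ independent uniform messages. A *phase* picks a copy uniformly at random and consists of $q$ *rounds*. A round takes the next unused message $m_t$ of this copy, and issues $2^{Cq}k$ independent requests from $\mathcal D_t(m_t)$ within the copy. When a copy has used all its messages, it gets a new independent sequence.

*The cost of Off.* Off keeps the current sets $S$ of all copies on its first $kT$ positions. Before a phase, it moves the set of the chosen copy to the front, paying at most $k^2T$. By (a), the accesses of the phase cost at most $q\cdot2^{Cq}k\cdot k=k^2T$.

Replacing the set $S$ of a copy takes at most $k$ exchanges of two elements, and so costs at most $2nk=2qk^2T$. This happens once per $q$ phases of that copy. Apart from an initial cost of $O(n^2)$, Off therefore pays at most $4k^2T$ per phase on average.

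*The cost of Alg.* Fix the random bits of Alg, a phase, and the history before it. Let $D=\varepsilon n/8$. An element of the chosen copy is *owned* if its position was at most $2D$ at the start of the phase, or has been at most $D$ at some time since.

A *purchase* occurs when an element becomes owned during the phase. A *miss* is a request that contains no owned element. A miss has access cost at least $D$, and a purchased element has been advanced by at least $D$ swaps. So Alg pays at least $D\cdot X$, where $X$ is the number of purchases and misses.

The copy is random, so the expected number of initially owned elements is at most $2D/T=\varepsilon|V|/4$. With probability at least $1/2$, this number is at most $\varepsilon|V|/2$. We condition on any such start.

Consider a round that begins with an owned set $A$ with $|A|\le\varepsilon|V|$. Its message is independent of all earlier requests, so it satisfies the conclusion of (b) with probability at least $1/2$. Fix such a message, and let $p$ be the probability that the round has more than $\varepsilon k$ purchases.

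With probability at least $1-p$, a given request of the round is preceded by at most $\varepsilon k$ purchases in this round. In that case, it is a miss with conditional probability at least $2^{-Cq}$. So the expected number of purchases and misses in the round is at least $p\,\varepsilon k+(1-p)k\ge\varepsilon k$. Averaging over the message, the round contributes at least $\varepsilon k/2$ to $\mathbf E[X]$.

We now distinguish two cases.

- With probability at least $1/2$, the phase ends with more than $\varepsilon|V|$ owned elements. Then the purchases alone give $\mathbf E[X]\ge\varepsilon|V|/4=\varepsilon qk/4$.
- Otherwise, each of the $q$ rounds begins with at most $\varepsilon|V|$ owned elements with probability at least $1/2$. Again $\mathbf E[X]\ge\varepsilon qk/4$.

Removing the conditioning on the start, Alg pays at least $D\cdot\varepsilon qk/8=\varepsilon^2q^2k^2T/64$ per phase in expectation. Letting the number of phases grow shows that its ratio is at least $\varepsilon^2q^2/256$. The matching upper bound is Theorem 7. $\square$

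### 6.2 Construction of the gadget

Write $q=Q^5$, where $Q$ is a large power of 4. Let $K=\mathbb F_q$ and $F=\mathbb F_Q$, and note that $\mathbb F_4\subseteq F$. A *cubic* is a univariate polynomial $G$ of degree at most 3. We denote its possibly zero coefficient of degree 3 by $\mathrm{lead}(G)$. Let $\mathcal G$ be the set of the $Q^4$ cubics over $F$.

**Messages.** Let $d=Q^4$. Fix distinct three-element sets $I_1,\dots,I_{q^2}\subseteq\{1,\dots,d\}$, and let $e_t$ be the indicator vector of $I_t$. A message is a pair $(\alpha,\beta)\in K\times F$. A sequence of messages $(\alpha_t,\beta_t)$ defines the polynomials
$$f(x)=\sum_t\alpha_t\prod_{i\in I_t}x_i\quad\text{on }K^d,\qquad g(y)=\sum_t\beta_t\prod_{i\in I_t}y_i\quad\text{on }F^d.$$
Both are homogeneous of degree 3. Hence $\tau\mapsto g(y+\tau w)$ is a cubic with leading coefficient $g(w)$, and likewise for $f$. Also, $f(e_t)=\alpha_t$ and $g(e_t)=\beta_t$.

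**Blocks and labels.** The set $V$ is a disjoint union of *blocks*, one for each triple $u=(x,y,w)\in K^d\times F^d\times F^d$. Each block is a copy of the set $K^{\mathcal G}$ of all functions $v:\mathcal G\to K$. Thus $|V|=Q^{12Q^4}\le2^q$.

A *label* is a pair $(G,z)\in\mathcal G\times K$, and $v$ *covers* this label if $v(G)=z$. The *true label* of block $u$ is $(G_u,f(x))$, where $G_u(\tau)=g(y+\tau w)$. The set $S$ consists of all elements that cover the true label of their block, so $|S|=|V|/q$.

Let $\mu$ be the uniform measure on $K^{\mathcal G}$. We write $\mu(B\mid G,z)$ for the measure of $B$ conditioned on $v(G)=z$. The next lemma, proved in Appendix A, turns any set of labels into $O(q)$ elements.

**Lemma 11.** *There is an absolute constant $C_0$ such that for every set $P$ of labels there is a random set $\Gamma(P)\subseteq K^{\mathcal G}$ with the following properties.*

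1. *It has at most $C_0q$ elements, and each label in $P$ is covered by one of them.*
2. *If $\mu(B)\le1/16$ and $\mu(B\mid G,z)\le1/8$ for all $(G,z)\in P$, then $\Pr[\Gamma(P)\cap B=\emptyset]\ge2^{-C_0q}$.*

**Tests.** Fix $t$. A *test* consists of independent uniform $x\in K^d$, $y,w\in F^d$, $\nu\in F$ and $\lambda_1,\dots,\lambda_{80}\in K$. For $\lambda\in K$ and $a\in\mathbb F_4$, let
$$u(\lambda,a)=\big(x+\lambda e_t,\ \ y-\nu(w+ae_t),\ \ w+ae_t\big).$$
For fixed $\lambda$ and $a$, this block is uniform and independent of $\nu$. The *key* of a label $(G,z)$ is the pair $(G(\nu),z)$.

Given a message $(\alpha,\beta)$, we call a tuple $(Z_1,\dots,Z_{80})$ of subsets of $K$ *admissible* if no cubic $\hat f$ over $K$ with $\mathrm{lead}(\hat f)=\alpha$ satisfies $\hat f(\lambda_i)\in Z_i$ for all $i$. For example, the tuple of empty sets is admissible.

**Requests.** To sample from $\mathcal D_t(\alpha,\beta)$, draw a test and proceed as follows.

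1. Choose an admissible tuple $(Z_1,\dots,Z_{80})$ uniformly at random.
2. Independently for each $i$ and each key $(\zeta,z)$ with $z\notin Z_i$, choose a uniform $\mathbb F_2$-linear map $\chi:F\to\mathbb F_2$. Then choose bits $(b_a)_{a\in\mathbb F_4}$ uniformly subject to $\sum_ab_a=\chi(\beta)+1$. Put a label $(G,z)$ with this key into the set $P_{i,a}$ if $\chi(\mathrm{lead}(G))\ne b_a$.
3. Independently for each of the 320 pairs $(i,a)$, draw $\Gamma(P_{i,a})$ in block $u(\lambda_i,a)$. The request is the union of these sets.

A request has at most $320C_0q$ elements.

### 6.3 Analysis of the gadget

**Lemma 12.** *The gadget has property (a).*

*Proof.* The cubic $\lambda\mapsto f(x+\lambda e_t)$ has leading coefficient $\alpha_t$. By admissibility, $z=f(x+\lambda_ie_t)\notin Z_i$ for some $i$. The true labels of the four blocks $u(\lambda_i,a)$ all have the key $(g(y),z)$.

The sum $\sum_{a\in\mathbb F_4}a^j$ equals 0 for $j=0,1,2$ and equals 1 for $j=3$. Hence
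$$\sum_a\mathrm{lead}(G_{u(\lambda_i,a)})=\sum_ag(w+ae_t)=g(e_t)=\beta_t.$$
Apply the map $\chi$ chosen for $i$ and this key. As $\sum_ab_a\ne\chi(\beta_t)$, the true label of some block $u(\lambda_i,a)$ lies in $P_{i,a}$. The request contains an element of that block covering this label, and this element is in $S$. $\square$

We turn to property (b). Fix $t$ and $A$, and let $A_u$ be the part of $A$ in block $u$. If $\mu(A_u)\le1/32$, define the *shortlist*
$$L_u=\{(G,z):\mu(A_u\mid G,z)>1/16\}.$$
Otherwise, let $L_u=\emptyset$.

**Lemma 13.** *For every block $u$, $|L_u|\le32q$.*

*Proof.* Assume that $\mu(A_u)\le1/32$. For $G\in\mathcal G$, consider the function $v\mapsto\mu(A_u\mid G,v(G))-\mu(A_u)$. These functions are projections of the indicator of $A_u$ onto pairwise orthogonal subspaces of $L^2(\mu)$. So their squared norms sum to at most $\mu(A_u)\le1/32$. Each label in $L_u$ contributes at least $(1/32)^2/q$ to this sum. $\square$

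Fix a test and a message $(\alpha,\beta)$. For $\lambda\in K$, let $Z(\lambda)$ be the set of all $z\in K$ for which some key $(\zeta,z)$ satisfies one of two conditions.

- **(i)** One of the four shortlists $L_{u(\lambda,a)}$ has two labels with this key.
- **(ii)** Each of the four shortlists has exactly one label with this key, and the leading coefficients of these labels sum to $\beta$.

The sets $Z(\lambda)$ do not depend on $\alpha$ or on $\lambda_1,\dots,\lambda_{80}$. We call the test *sound* for the message if the tuple $(Z(\lambda_1),\dots,Z(\lambda_{80}))$ is admissible. The next proof first uses $\beta$ to make the sets $Z(\lambda)$ sparse, and then uses $\alpha$ to exclude all cubics through them.

**Lemma 14.** *For large $Q$, a random test is sound for a uniformly random message with probability at least $3/4$.*

*Proof.* Fix $\lambda$ and $a$, and condition on the block $u(\lambda,a)$, which leaves $\nu$ uniform. Suppose that its shortlist has $n_z$ labels with second component $z$. Distinct cubics agree on at most three points. So two of these labels share a key with probability at most
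$$\min\{1,\ 3n_z^2/(2Q)\}\le2n_z/\sqrt Q.$$
By Lemma 13, condition (i) contributes at most $4\cdot64q/\sqrt Q$ to $\mathbf E|Z(\lambda)|$.

For a fixed test, at most $32q$ keys occur exactly once in each of the four shortlists. Each of them satisfies (ii) with probability $1/Q$ over $\beta$. Altogether, $\mathbf E|Z(\lambda)|\le288q/\sqrt Q$.

Let $\gamma=Q^{-1/5}$ and $W=\sum_\lambda|Z(\lambda)|$. By Markov's inequality, $W<\gamma^2q^2/6$ except with probability $1728\,Q^{-1/10}$. Fix any sets $Z(\lambda)$ that satisfy this bound.

Call a cubic $\hat f$ over $K$ *heavy* if $\hat f(\lambda)\in Z(\lambda)$ for at least $\gamma q$ values of $\lambda$. If there were $h=\lceil\gamma q/3\rceil$ heavy cubics, then inclusion-exclusion on their graphs would give
$$W\ge h\gamma q-3\binom h2\ge\frac{h\gamma q}2\ge\frac{\gamma^2q^2}6.$$
So there are fewer than $\gamma q/3$ heavy cubics. The probability that one of them has leading coefficient $\alpha$ is at most $\gamma/3$.

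If none has, then each of the $q^3$ cubics with leading coefficient $\alpha$ satisfies $\hat f(\lambda_i)\in Z(\lambda_i)$ for all $i$ with probability at most $\gamma^{80}$. A union bound gives $q^3\gamma^{80}=1/Q$. The total failure probability is at most $1728\,Q^{-1/10}+\gamma/3+1/Q$, which tends to zero. $\square$

*Proof of Lemma 10.* Only (b) remains. By Lemma 14 and Markov's inequality, for at least half of the messages a random test is sound with probability at least $1/2$. Fix such a message and any $N$ with $|N|\le\varepsilon k$. Let $N_u$ be the part of $N$ in block $u$.

Call a block *crowded* if $\mu(A_u)>1/32$ or $\mu(N_u)>1/(32q)$. At most a $64\varepsilon$ fraction of the blocks is crowded, and $320\cdot64\varepsilon<1/4$. So with probability at least $1/4$, the test is sound and none of the blocks $u(\lambda_i,a)$ is crowded. We fix such a test and follow the three sampling steps.

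*Step 1.* There are at most $2^{80q}$ admissible tuples. So with probability at least $2^{-80q}$, we get $Z_i=Z(\lambda_i)$ for all $i$. Assume that this happens.

*Step 2.* Fix $i$ and a key $(\zeta,z)$ with $z\notin Z_i$. By (i), each shortlist $L_{u(\lambda_i,a)}$ has at most one label $(G_a,z)$ with this key. This label stays outside $P_{i,a}$ exactly when $b_a=\chi(\mathrm{lead}(G_a))$.

- If at most three of the shortlists have such a label, the corresponding bits are independent and uniform given $\chi$. They all match with probability at least $1/8$.
- If all four have one, then $\beta+\sum_a\mathrm{lead}(G_a)\ne0$ by (ii). With probability $1/2$, the map $\chi$ sends this value to 1. The matching bits are then one of the eight allowed choices, so they are chosen with overall probability $1/16$.

At most $320\cdot32q$ pairs of an index and a key involve a shortlisted label. So with probability at least $16^{-10240q}$, every set $P_{i,a}$ is disjoint from $L_{u(\lambda_i,a)}$. Assume that this happens.

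*Step 3.* Let $u=u(\lambda_i,a)$ and $B=A_u\cup N_u$. As $u$ is not crowded, $\mu(B)\le1/16$. Every label $(G,z)\in P_{i,a}$ lies outside $L_u$, and so
$$\mu(B\mid G,z)\le1/16+q\,\mu(N_u)\le1/8.$$
By Lemma 11, all 320 sets avoid $A\cup N$ with probability at least $2^{-320C_0q}$.

The product of these probabilities is at least $2^{-Cq}$ for a sufficiently large absolute constant $C\ge320C_0$. $\square$

## 7 Final remarks

We have determined the deterministic and randomized competitive ratios of online MSSC in the dynamic scenario, up to constant factors. Randomization gives no asymptotic gain when $r=O(\log n)$. For unrestricted requests, it lowers the ratio from $\Theta(n)$ to $\Theta(\log^2n)$.

We did not optimize constants, and those in Theorem 9 are very poor. Unlike the algorithm of [1], RDR has an additive term in its guarantee and takes $r$ as a parameter. Setting $\sigma=2\ln n$ gives the ratio $O(\log^2n)$ without knowledge of $r$. Our results leave open the ratio against adaptive-online adversaries when $r$ is much larger than $\log n$.

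## A Omitted proofs

We use two standard facts.

- *Efron–Stein decomposition* [14, Section 8.3]. A function $\psi$ of finitely many independent, finitely supported variables $(Y_i)$ can be written as $\sum_J\psi_J$, where $J$ ranges over sets of indices. The terms are pairwise orthogonal, $\psi_J$ depends only on $Y_J=(Y_i)_{i\in J}$, and $\mathbf E[\psi\mid Y_J]=\sum_{J'\subseteq J}\psi_{J'}$.
- *A consequence of Bennett's inequality* [15, Theorem 2.9]. Let $\xi_i\le b$ be independent centered variables with total variance at most $\rho$, where $b>0$. Then $\Pr[\sum_i\xi_i\ge a]\le(e\rho/(ab))^{a/b}$ for all $a>0$.

*Proof of Lemma 11.* We may assume that for each $G$, the set $P$ contains at most $q/2$ labels $(G,z)$. Otherwise, split $K$ into two halves and cover the two corresponding parts of $P$ independently, which doubles $C_0$. Let $\varphi_G(z)=z$ if $(G,z)\in P$, and let $\varphi_G(z)=*$ otherwise.

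*The random set.* Draw $X\in K^{\mathcal G}$ uniformly, and let $X_c(G)=X(G)+c$ for $c\in K$. Give each $G\in\mathcal G$ an independent uniform infinite bit string. For a finite bit string $\omega$, let $J_\omega$ be the set of those $G$ whose strings start with $\omega$.

We view the pairs $(c,\omega)$ as nodes of $q$ infinite binary trees. Let $\mu_{c,\omega}$ be the uniform distribution on the functions $v$ that satisfy
$$\varphi_G(v(G))=\varphi_G(X_c(G))\quad\text{for all }G\in J_\omega.$$

Let $M=2^{15}q$. Consider the forests that arise from the $q$ roots by at most $M$ operations, each giving a leaf its two children. Such a forest has at most $q+M$ leaves. It is determined by one bit per node in preorder, so there are at most $2^{q+2M}$ such forests.

Choose one of these forests uniformly, independently of everything else. For each of its leaves $(c,\omega)$, draw an independent element from $\mu_{c,\omega}$. These elements form $\Gamma(P)$.

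To check the first property, take $(G,z)\in P$ and let $c=z-X(G)$. Some leaf $(c,\omega)$ has $G\in J_\omega$, and the element drawn for this leaf satisfies $v(G)=z$.

*Bad nodes.* Fix $B$ as in the second property. Call a node *bad* if $\mu_{c,\omega}(B)>1/2$. Let $\rho=2^{-|\omega|}$. We claim that $(c,\omega)$ is bad with probability at most $2^{13}\rho^2$.

The variables $Y_G=\varphi_G(X_c(G))$ are independent. The set $J_\omega$ is independent of them and contains each $G$ independently with probability $\rho$. Let $\psi(Y)=\Pr[X_c\in B\mid Y]$. Then $\sum_J\mathbf E[\psi_J^2]\le1$, and
$$\mu_{c,\omega}(B)=\mu(B)+\sum_{G\in J_\omega}\psi_{\{G\}}+\sum_{J\subseteq J_\omega,\ |J|\ge2}\psi_J.\tag{2}$$

We have $\psi_{\{G\}}\le\Pr[X_c\in B\mid Y_G]\le1/8$. For $Y_G\ne*$, this is the assumption on $B$. For $Y_G=*$, it follows from $\Pr[Y_G=*]\ge1/2$ and $\mu(B)\le1/16$.

Thus the variables $\mathbf 1[G\in J_\omega]\cdot\psi_{\{G\}}$ are independent, centered and at most $1/8$, and their total variance is at most $\rho$. By Bennett's inequality, the first sum in (2) reaches $1/4$ with probability at most $(32e\rho)^2$.

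By orthogonality, the second sum in (2) has second moment $\sum_{|J|\ge2}\rho^{|J|}\,\mathbf E[\psi_J^2]\le\rho^2$. So it reaches $1/8$ with probability at most $64\rho^2$. The claim follows, because $1/16+1/4+1/8<1/2$ and $(32e)^2+64<2^{13}$.

*Avoiding $B$.* The expected number of bad nodes is at most
$$q\sum_{i\ge0}2^i\cdot2^{13}\cdot4^{-i}=2^{14}q.$$
So with probability at least $1/2$, there are at most $M$ bad nodes. In that case, start from the roots and expand bad leaves for as long as possible. The result is an allowed forest without bad leaves, and it is the chosen forest with probability at least $2^{-(q+2M)}$.

If it is chosen, each of the at most $q+M$ drawn elements independently avoids $B$ with probability at least $1/2$. Altogether,
$$\Pr[\Gamma(P)\cap B=\emptyset]\ge2^{-1-2q-3M}=2^{-O(q)}.\qquad\square$$
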